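# Conical, orbifold and combinatorial torsion on arbitrary compact orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dai and Yu proved that Dar's conical analytic torsion equals Ma's orbifold analytic torsion when the singularities are isolated and the isotropy groups act trivially on the flat bundle. We remove both hypotheses. We then compute the common value combinatorially, by proving a Cheeger–Müller/Bismut–Zhang theorem for every compact effective orbifold, every flat orbifold bundle and every Morse function. The orbifold need not be a quotient of a manifold by a finite group, and no Smale transversality is assumed.

## 1. Introduction

### Previous results

Dai and Yu [DY] proved $T_{\rm c}=T_{\rm o}$ for orbifolds with isolated conical singularities and flat bundles with trivial isotropy action. Their proof is written in even dimension. Here $T_{\rm c}$ is the $L^2$ analytic torsion of the regular part, which Dar [Da] introduced in order to extend the Cheeger–Müller theorem [Che, Mü] to singular spaces, and $T_{\rm o}$ is the orbifold torsion defined following Ma [Ma].

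Shen and Yu [SY1] later proved the anomaly formula for $T_{\rm o}$ on all compact orbifolds. Comparisons with combinatorial torsion are known in the following cases:

- manifolds with arbitrary flat bundles (Bismut–Zhang [BZ1]);
- quotients of closed manifolds by finite groups (Lott–Rothenberg [LR], Lück [Lü], and Bismut–Zhang [BZ2], who treat arbitrary flat bundles using an invariant Morse–Smale gradient);
- isolated conical singularities (Ludwig [Lu], Hartmann–Spreafico [HS]) and certain wedge singularities of depth one (Albin–Rochon–Sher [ARS]).

The lack of a Cheeger–Müller theorem for orbifolds is pointed out by Fedosova [Fe]. To my knowledge the general case has remained open.

### Notation

Let $X$ be a closed effective orbifold. It may be non-orientable and may have mirrors, that is, singular strata of codimension one. Let $F$ be a complex flat orbifold bundle, given in each chart $(\tilde U,G_U)$ by a $G_U$-equivariant flat bundle. Real bundles are treated by complexification. Let $g$ and $h$ be arbitrary orbifold metrics on $TX$ and $F$. Put
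$$2\log T_{\rm o}=\sum_k(-1)^kk\log{\det}'\Delta_k,\qquad \lambda(X)=\bigotimes_k\big(\det H^k(X,F)\big)^{(-1)^k}.$$
The Ray–Singer metric on $\lambda(X)$ is $\|\cdot\|_{RS}=T_{\rm o}\,|\cdot|_{L^2}$.

A form $\alpha$ on the inertia orbifold $\Lambda X$ is a compatible family of forms $\alpha_\gamma$ on the fixed sets $\tilde U^\gamma$, $\gamma\in G_U$. For orientation-twisted forms and a partition of unity $\rho_U$, set
$$\int_{\Lambda X}\alpha=\sum_U\frac1{|G_U|}\sum_{\gamma\in G_U}\int_{\tilde U^\gamma}\rho_U\,\alpha_\gamma .$$
We use the closed 1-form $\theta_\gamma=\operatorname{tr}(\gamma h^{-1}\nabla^Fh)$, and the Euler form $e$ and Mathai–Quillen form $\Psi$ of $T\tilde U^\gamma$ (see §3).

Let $\gamma$ be an orthogonal transformation of $V$, with eigenvalues $e^{2\pi i\alpha_j}$, $0<\alpha_j\le1$, on $V\otimes\mathbb C$. With $\psi=\Gamma'/\Gamma$, put
$$\epsilon(\gamma)=(-1)^{\dim V^\gamma},\qquad \kappa(\gamma)=\frac12\sum_j\big(\psi(1)-\psi(\alpha_j)\big).$$

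### The two analytic torsions

Let $B$ be the set of points whose isotropy group is generated by one reflection, and let $S$ be the rest of the singular set. Then $X\setminus S$ is a manifold with boundary $B$ and interior $X_{\rm reg}$. The reflection splits $F|_B$ into eigenbundles $F^+\oplus F^-$.

Let $d_{\rm c}$ be the $L^2$ closure of $d$ on the compactly supported forms on $X\setminus S$ that are smooth up to $B$ and whose pullback to $B$ has values in $F^+$. Let $T_{\rm c}$ be the torsion of $d_{\rm c}$. When $B=\emptyset$, we have $d_{\rm c}=d_{\min}$ on $X_{\rm reg}$, as in [Da, DY].

**Theorem 1.** *The operator $d_{\rm c}$ is the closure of the orbifold de Rham differential. Hence the two Laplacians coincide, and*
$$T_{\rm c}(X,g,h)=T_{\rm o}(X,g,h).$$
*If $F^-=0$, then $d_{\rm c}=d_{\max}$ on $X_{\rm reg}$. If there are no mirrors, then $d_{\min}=d_{\max}$.*

Thus $\|\cdot\|_{RS}$ is also the conical Ray–Singer metric. The proof of Theorem 1 is short. The main work of the paper is the computation of this metric.

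### The common value

Let $f$ be a Morse function on $X$. Such functions are dense, and the equivariant Morse lemma holds [He]. At a critical point $x$, let $G_x$ be the isotropy group and let $V_x^-\oplus V_x^+$ be an invariant splitting of the tangent space into negative and positive subspaces for the Hessian. Write $\gamma_\pm=\gamma|_{V_x^\pm}$, and let $o_x$ be the orientation line of $V_x^-$.

Suppose the regular values $a<b$ enclose one critical value. Restriction to the descending discs identifies $H^\bullet(\{f\le b\},\{f\le a\};F)$ with the sum, over the critical points at that level, of the spaces $(F_x\otimes o_x)^{G_x}$ in degree $\operatorname{ind}x$. The long exact sequences of the sublevel sets therefore give, up to sign,
$$\lambda(X)\cong\bigotimes_{x\in\operatorname{Crit}f}\big(\det (F_x\otimes o_x)^{G_x}\big)^{(-1)^{\operatorname{ind}x}}.$$
The **Milnor metric** $\|\cdot\|_{M}$ is induced by the Hermitian forms $|G_x|^{-1}h_x$. For a Morse–Smale gradient on a manifold it is the metric of [BZ1]; the definition by a filtration follows [SY2].

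**Theorem 2.** *For all $X,F,g,h,f$ as above,*
$$\log\frac{\|\cdot\|^2_{RS}}{\|\cdot\|^2_{M}}
=-\int_{\Lambda X}\theta\wedge(\nabla f)^*\Psi
+\sum_{x\in\operatorname{Crit}f}\frac1{|G_x|}\sum_{\gamma\in G_x}\operatorname{tr}(\gamma|F_x)\,\epsilon(\gamma_-)\big(\kappa(\gamma_+)-\kappa(\gamma_-)\big).$$

Call $f$ *stable* if each $G_x$ acts trivially on $V_x^-$. Stable Morse functions always exist (§7). Their descending discs are cells of constant isotropy, and $\|\cdot\|_M$ is the corresponding Reidemeister metric, with each cell weighted by $|G_x|^{-1}$.

**Corollary 3.**

(a) *Suppose $\theta=0$ on $\Lambda X$, as happens when $h$ is flat, and let $f$ be stable. Then*
$$\log\frac{\|\cdot\|^2_{RS}}{\|\cdot\|^2_{M}}=\int_{\Lambda X}\kappa(\gamma|TX)\operatorname{tr}(\gamma|F)\,e .$$
*In particular $\|\cdot\|_{RS}=\|\cdot\|_M$ if $X$ is odd-dimensional and locally orientable.*

(b) *Suppose the isotropy groups act trivially on $F$, as in* [DY]*, and $h$ induces a flat metric on $\det F$. Let $\|\cdot\|_R$ be the classical Reidemeister metric of the underlying polyhedron. For any triangulation with isotropy of constant order $|G_\sigma|$ on each open simplex $\sigma$,*
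$$\log\frac{\|\cdot\|^2_{RS}}{\|\cdot\|^2_{R}}=\operatorname{rk}F\,\Big(\int_{\Lambda X}\kappa(\gamma|TX)\,e-\sum_\sigma(-1)^{\dim\sigma}\log|G_\sigma|\Big).$$

### Method

We prove a gluing formula along singular hypersurfaces, using Vishik's moving boundary conditions [Vi] and a gauge transformation as in Lesch [Le]. Lesch's theorem requires a smooth compact hypersurface, so it does not apply here. In the spirit of Cheeger's surgery proof [Che], gluing localizes the problem to charts at the critical points, where we compute directly. Digamma terms of this kind occur for finite group actions in [BZ2]. We do not use that theorem, or the Cheeger–Müller theorem.

## 2. Proof of Theorem 1

Let $\bar d$ be the closure of the orbifold differential and $d^\dagger$ its formal adjoint. By Friedrichs mollification in charts, $\bar d$ is also the maximal extension on the orbifold. That is, $\bar d=(d^\dagger)^*$, where $d^\dagger$ acts on smooth orbifold forms.

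We use the standard logarithmic cutoff. In a chart, $S$ lifts to a finite union of submanifolds of codimension at least two. So $\rho=\operatorname{dist}(\cdot,S)$ satisfies $\operatorname{vol}\{\rho\le r\}=O(r^2)$. Let $\eta_\delta$ equal $0$ for $\rho\le\delta^2$, equal $1$ for $\rho\ge\delta$, and equal $\log(\rho/\delta^2)/|\log\delta|$ in between. Summing over dyadic shells gives
$$\|d\eta_\delta\|_{L^2}^2=O(1/|\log\delta|).$$
Hence $\eta_\delta\omega\to\omega$ in $H^1$ for every smooth orbifold form $\omega$. After mollifying, we see that the smooth orbifold forms vanishing near $S$ are a core for both $d$ and $d^\dagger$.

These forms satisfy the boundary condition defining $d_{\rm c}$, so $\bar d\subset d_{\rm c}$. Conversely, take a form satisfying that condition and extend it equivariantly across the mirror in a chart. Its tangential part is continuous, so its distributional differential is in $L^2$. Thus $d_{\rm c}\subset\bar d$. The Hilbert complexes are equal, and so are their Laplacians and torsions.

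Now suppose $F^-=0$, and let $\omega$ be a smooth orbifold form vanishing near $S$. With $r=\operatorname{dist}(\cdot,B)$, reflection invariance gives $i_{\nabla r}\omega=O(r)$. Let $\eta$ be smooth, zero near $0$ and one on $[1,\infty)$. Then
$$\|[d^\dagger,\eta(r/\delta)]\omega\|_{L^2}=O(\delta^{1/2}).$$
So forms compactly supported in $X_{\rm reg}$ are a core for $d^\dagger$. Taking adjoints gives $\bar d=d_{\max}$. This includes the case $B=\emptyset$, in which also $d_{\rm c}=d_{\min}$. ∎

## 3. Standard tools

We use Hodge theory, heat expansions and finite propagation speed on closed orbifolds [Ma, SY1]. From now on $T=T_{\rm o}$. Euler characteristics have coefficients in $F$ unless stated otherwise.

**Faces as mirrors.** Let $M$ be a compact orbifold with corners, with each face labelled *absolute* or *relative*. Call $(g,h)$ *cylindrical* if they are products on compatible collars of the faces. Reflect the charts in the faces, and let the reflection act on $F$ by $+1$ at absolute faces and by $-1$ at relative faces. This makes $M$ a closed orbifold with a flat bundle. Its cohomology is $H^\bullet(M,\partial_{\rm rel}M;F)$, and its Laplacian has the indicated boundary conditions. Results about closed orbifolds therefore apply to $M$.

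**Products.** Separation of variables and the McKean–Singer formula give
$$\log T(M\times M')=\chi(M')\log T(M)+\chi(M)\log T(M').\tag{3.1}$$
The same holds with a finite-order symmetry inserted in all traces. An interval with one absolute and one relative end is acyclic and has $2\log T=-\log2$, since the Dirichlet–Neumann determinant is $2$.

**The Mathai–Quillen form** [BZ1, Ch. III]. Let $\pi:E\to M$ be a Euclidean bundle with a metric connection. Pull back its Gaussian Thom form by $(t,v)\mapsto tv$ and integrate over $t\in[0,\infty)$. The negative of the result is the form $\Psi$ on $E\setminus0$. It is natural and invariant under positive dilations, and in positive rank it satisfies
$$d\Psi=\pi^*e(E),\qquad\int_{\text{fibre sphere}}\Psi=-1 .$$
In rank zero, $\Psi=0$ and $e=1$. If $E=\mathbb R\nu\oplus E'$ with $\nu$ a parallel unit section, multiplicativity of the Thom form gives
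$$\nu^*\Psi=-\tfrac12e(E').\tag{3.2}$$
The pullback of $\Psi$ by a vector field with nondegenerate zeros is integrable.

**The anomaly formula** [SY1, Theorem 0.3]. Let $(g_s,h_s)$, $0\le s\le1$, be metrics on a closed orbifold $Z$. Define $\hat\theta,\hat e,\hat\Psi$ over $[0,1]\times\Lambda Z$ using $h_s$ and the connection $\nabla^{g_s}+ds\,(\partial_s+\frac12g_s^{-1}\dot g_s)$. Then
$$\log\frac{\|\cdot\|^2_{RS,1}}{\|\cdot\|^2_{RS,0}}=\mathcal A(Z):=\int_{[0,1]\times\Lambda Z}\hat\theta\wedge\hat e.\tag{3.3}$$
The integral is independent of the path by Stokes' theorem. The form stated in [SY1] results from varying first $h$ and then $g$. In particular, when $h$ is flat, $\|\cdot\|_{RS}$ does not depend on $g$.

## 4. Gluing along an orbifold hypersurface

**Proposition 4.** *Let $Z=Z_1\cup_YZ_2$ be a closed orbifold. Suppose the closed orbifold $Y$ has a collar $Y\times(-\ell,\ell)$ on which $g$ and $h$ are products. Label $Y$ absolute in $Z_1$ and relative in $Z_2$. Under the isomorphism $\lambda(Z)\cong\lambda(Z_1)\otimes\lambda(Z_2)$ given by the long exact sequence,*
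$$\|\cdot\|^2_{RS,Z}=2^{\chi(Y)}\,\|\cdot\|^2_{RS,Z_1}\otimes\|\cdot\|^2_{RS,Z_2}.$$

*Proof.* Let $\mathcal D=\mathcal D_1\oplus\mathcal D_2$ be the domain of the closed differential $d$ on $Z_1\sqcup Z_2$. As usual for absolute and relative conditions, $\mathcal D_1$ imposes no condition at $Y$, and $\mathcal D_2$ consists of the forms whose extension by zero lies in $\operatorname{dom}d_Z$.

Let $r$ be the distance to $Y$. The set $\{r<\ell\}$ in $Z_1\sqcup Z_2$ consists of two copies of $Y\times[0,\ell)$. Forms on it are columns $(\omega_1,\omega_2)$, acted on by
$$\Pi=\begin{pmatrix}0&0\\0&1\end{pmatrix},\qquad N=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Extend $\Pi$ globally as the indicator function of $Z_2$. Choose a smooth $\varphi(r)$ equal to $1$ near $0$ and supported in $[0,\ell)$. The description of $\mathcal D$ has two consequences:

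- A smooth matrix function of $r$ that is constant and upper triangular near $r=0$ preserves the boundary condition of $\mathcal D$.
- The map $1+\varphi N$ is a bijection from $\mathcal D$ onto $\operatorname{dom}d_Z$. It is extension by zero on $\mathcal D_2$, and it commutes with restriction to $Z_1$.

For $0\le t\le\pi/4$ put
$$\mathsf d_t=d+(\tan t)\,d\varphi\wedge N,\qquad d_t=d+t\,d\varphi\wedge J,$$
$$U_t=e^{t\varphi J},\qquad M_t=U_t^{-1}\big(1+(\tan t)\varphi N\big).$$
Near $r=0$, $M_t=\begin{pmatrix}1/\cos t&\sin t\\0&\cos t\end{pmatrix}$. Hence $M_t:(\mathcal D,\mathsf d_t)\to(\mathcal D,d_t)$ is an isomorphism of complexes.

Fix $0\ne\sigma\in\lambda(Z_1)\otimes\lambda(Z_2)$. The exact sequence
$$0\to(\mathcal D_2,d)\to(\mathcal D,\mathsf d_t)\to(\mathcal D_1,d)\to0\tag{4.1}$$
and the map $M_t$ carry $\sigma$ to an element $\sigma_t\in\det H(\mathcal D,d_t)$. Let $L(t)=\log\|\sigma_t\|_{RS}^2$; Step 1 shows that this is defined.

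At $t=\pi/4$, the unitary $U_t$ identifies $(\mathcal D,d_t)$ with the de Rham complex of $Z$, and $U_tM_t=1+\varphi N$. So we must prove
$$L(\pi/4)-L(0)=\chi(Y)\log2.$$

**Step 1: small time.** Put $D_t=d_t+d_t^*$ and $\Delta_t=D_t^2$. The difference $D_t-D_0$ is linear in $t$ and bounded on every Sobolev space. Let $\eta$ be the indicator function of $\{r\le\ell/2\}$. Let $O_t$ equal $e^{tJ}$ on $\{r<\ell\}$ and $1$ elsewhere.

The operator $U_tD_tU_t^{-1}$ agrees with $D_0$ away from $Y$. On $\{r<\ell\}$ it agrees with $O_tD_0O_t^{-1}$, boundary condition included. Its commutator with a function $\rho(r)$ is bounded by $\sup|\rho'|$, so its wave group propagates with speed at most one in $r$. Therefore, for $|s|<\ell/4$,
$$U_te^{isD_t}U_t^{-1}=e^{isD_0}(1-\eta)+O_te^{isD_0}\eta\,O_t^{-1}.$$

Write $e^{-uz^2}=p_u(z)+q_u(z)$, where $\hat p_u$ is supported in $(-\ell/4,\ell/4)$ and $q_u=O(u^\infty)$ in Schwartz space as $u\to0$. The eigenvalue counting functions of the $D_t$ have a uniform polynomial bound. It follows that
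$$U_te^{-u\Delta_t}U_t^{-1}=e^{-u\Delta_0}(1-\eta)+O_te^{-u\Delta_0}\eta\,O_t^{-1}+O(u^\infty)$$
in trace norm, uniformly in $t$. In each degree we obtain
$$\operatorname{Tr}e^{-u\Delta_t}-\operatorname{Tr}e^{-u\Delta_0}=O(u^\infty),\tag{4.2}$$
so the torsion $T_t$ of $d_t$ is defined.

On the collar, the diagonal part of $O_t^{-1}\Pi O_t-\Pi$ is $\sin^2t\,(1-2\Pi)$, and $e^{-u\Delta_0}$ is block diagonal. On a half-line, the method of images gives supertrace $+\frac12$ at an absolute end and $-\frac12$ at a relative end. The factor $Y$ contributes $\chi(Y)$ by McKean–Singer. With $\chi_2=\chi(Z_2,Y)$, this gives
$$\operatorname{Str}\big(U_t^{-1}\Pi U_t\,e^{-u\Delta_t}\big)=\chi_2+\chi(Y)\sin^2t+O(u^\infty).\tag{4.3}$$

**Step 2: the derivative for $t>0$.** The map
$$A_t=M_t(\tan t)^\Pi=U_t^{-1}(\tan t)^\Pi(1+\varphi N)$$
is an isomorphism $(\mathcal D,\mathsf d_{\pi/4})\to(\mathcal D,d_t)$. So the harmonic projection $\mathsf P_t$ has constant rank and is smooth in $t$. The operator $(\tan t)^\Pi$ acts by $\tan t$ on the subcomplex in (4.1) and by $1$ on the quotient. Hence
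$$\sigma_t=(\tan t)^{-\chi_2}A_t\sigma'$$
for a fixed $\sigma'$. The bounded operator
$$R=\dot A_tA_t^{-1}=-\varphi J+\frac{U_t^{-1}\Pi U_t}{\sin t\cos t}$$
preserves $\mathcal D$, and $\dot d_t=[R,d_t]$ on $\mathcal D$.

Let $\mathsf k$ be the degree operator. Duhamel's formula, cyclicity of the supertrace and $[\mathsf k,\dot d_t]=\dot d_t$ give
$$\partial_t\operatorname{Str}(\mathsf ke^{-u\Delta_t})=-2u\operatorname{Re}\operatorname{Str}(\dot d_td_t^*e^{-u\Delta_t})=2u\,\partial_u\operatorname{Re}\operatorname{Str}(Re^{-u\Delta_t}).$$
In the second equality $d_t$ is moved around the supertrace. This is allowed because $R$ preserves $\mathcal D$ and $e^{-u\Delta_t/2}d_t$ extends to a trace class operator. Integrating against $-du/u$, and using (4.2), yields
$$\partial_t(2\log T_t)=2\lim_{u\to0}\operatorname{Re}\operatorname{Str}(Re^{-u\Delta_t})-2\operatorname{Re}\operatorname{Str}(R\mathsf P_t).$$
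The limit exists locally uniformly in $t$ by (4.3), because the skew-adjoint term $\varphi J$ does not contribute to the real part.

If $\alpha$ is harmonic at $t_0$, its transported class has harmonic representative $\mathsf P_tA_tA_{t_0}^{-1}\alpha$. Since $\mathsf P\dot{\mathsf P}\mathsf P=0$, the derivative of its squared norm at $t_0$ is $2\operatorname{Re}\langle R\alpha,\alpha\rangle$. Thus
$$\partial_t\log|A_t\sigma'|^2_{L^2}=2\operatorname{Re}\operatorname{Str}(R\mathsf P_t).$$
Adding the contributions gives
$$L'(t)=\frac{2(\chi_2+\chi(Y)\sin^2t)-2\chi_2}{\sin t\cos t}=2\chi(Y)\tan t.$$
The integral of this over $(0,\pi/4)$ is $\chi(Y)\log2$.

**Step 3: continuity at $t=0$.** The cohomology may jump here, so we use a fixed finite-dimensional model. Let $C=\ker\Delta_0$ and $b=d\varphi\wedge N$. Let $Q_t$ be the spectral projection of $\Delta_t$ onto $[0,a]$, where $a>0$ is below the positive spectrum of $\Delta_0$. Give $C$ the differential $(\tan t)Q_0b$, and set
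$$i_t\alpha=\alpha-(\tan t)\,d^*\Delta_0^{-1}(1-Q_0)\,b\alpha .$$
The form $b\alpha\in\mathcal D_2$ is closed, and $b$ vanishes on $\mathcal D_2$. So $i_t$ is a chain map into $(\mathcal D,\mathsf d_t)$. It respects (4.1) and induces the identity on the cohomology of the subcomplex and of the quotient.

The chain map $j_t=Q_tM_ti_t:C\to\operatorname{ran}Q_t$ tends to the identity as $t\to0$, so it is an isomorphism for small $t$. By naturality of the long exact sequence, $(\det j_t)\sigma$ corresponds to $\pm\sigma_t$ under $\det\operatorname{ran}Q_t\cong\det H(\mathcal D,d_t)$. Therefore
$$\|\sigma_t\|_{RS}=|(\det j_t)\sigma|_{L^2}\;T_t^{>a},$$
where $T_t^{>a}$ is the torsion formed from the eigenvalues above $a$.

The first factor is continuous at $0$. For the second, consider in each degree
$$\operatorname{Tr}\big((1-Q_t)e^{-u\Delta_t}\big)-\operatorname{Tr}\big((1-Q_0)e^{-u\Delta_0}\big).$$
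This tends to $0$ with $t$ for fixed $u$. Uniformly for small $t$, it is $O(u)$ as $u\to0$ by (4.2), and it decays exponentially as $u\to\infty$. Dominated convergence gives $T_t^{>a}\to T_0$. So $L$ is continuous at $0$. ∎

## 5. Localization at the critical points

Choose disjoint Morse charts in which $f=f(x)-|v|^2+|w|^2$ for $(v,w)\in V_x^-\oplus V_x^+$. On $X\setminus\operatorname{Crit}f$, fix a vector field $\xi$ with $\xi f=1$ that equals $(-v,w)/(2|v|^2+2|w|^2)$ near each critical point. Its flow gives collars of all regular level sets.

Let $W=f^{-1}[a,b]$, with $a,b$ regular values. Label $\partial_-W=f^{-1}(a)$ relative and $\partial_+W=f^{-1}(b)$ absolute. Use cylindrical metrics of the form $g=df^2+g_{\partial W}$ near the boundary. The Milnor metric on $\lambda(W)$ is defined as before. Set
$$\mathcal E(W)=\log\frac{\|\cdot\|^2_{RS}}{\|\cdot\|^2_M}+\int_{\Lambda W}\theta\wedge(\nabla f)^*\Psi+\frac{\log2}2\,\chi(\partial W).$$
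Here, and in $\mathcal A(W)$ below, $\Lambda W$ is formed from the charts of $X$, without the added boundary reflections. Theorem 2 is a formula for $\mathcal E(X)$.

**Lemma 5.** *The number $\mathcal E(W)$ is independent of $g$ and $h$. It is additive when $W$ is cut along a regular level set.*

*Proof.* Join two pairs of metrics by a linear path. The group elements involving a boundary reflection have fixed sets in $\partial_\pm W$, and they enter (3.3) with weight $\pm\frac12$. So the change in $\log\|\cdot\|^2_{RS}$ is
$$\mathcal A(W)+\tfrac12\mathcal A(\partial_+W)-\tfrac12\mathcal A(\partial_-W).$$
Since $(-1)^{\operatorname{ind}x}\det\gamma_-=\epsilon(\gamma_-)$, the change in $\log\|\cdot\|_M^2$ is
$$m=\sum_x\frac1{|G_x|}\sum_{\gamma\in G_x}\epsilon(\gamma_-)\int_0^1\operatorname{tr}(\gamma h_s^{-1}\dot h_s)(x)\,ds.$$
Let $I_s=\int_{\Lambda W}\theta\wedge(\nabla f)^*\Psi$, computed with $(g_s,h_s)$.

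Away from the critical points, the form $\hat\theta\wedge(\nabla^{g_s}f)^*\hat\Psi$ has differential $-\hat\theta\wedge\hat e$. Apply Stokes' theorem on $[0,1]\times\Lambda W$ with small tubes around the critical points removed. The index of $\nabla f$ on $\tilde U^\gamma$ at $x$ is $\epsilon(\gamma_-)$, and (3.2) evaluates the terms on $\partial_\pm W$. In the limit,
$$-\mathcal A(W)=I_1-I_0-m+\tfrac12\mathcal A(\partial_+W)-\tfrac12\mathcal A(\partial_-W).$$
Zero-dimensional fixed sets contribute equally to $\mathcal A(W)$ and $m$, so the identity holds for them too. This proves independence of the metrics.

For additivity, choose metrics that are products near the cut $Y$. The Milnor metric is multiplicative by definition, and the integral is additive. The factor $2^{\chi(Y)}$ of Proposition 4 matches the boundary terms of the two new copies of $Y$. ∎

### Equivariant notation

Let $M$ be a compact manifold with labelled faces, and suppose that $H^\bullet(M,\partial_{\rm rel}M;\mathbb Z)$ is either zero or a single copy of $\mathbb Z$. Let $\gamma$ be a finite-order symmetry preserving the labels and a cylindrical metric. Write $\chi_\gamma(M)$ for its Lefschetz number and $T_\gamma(M)$ for the torsion with $\gamma$ inserted in the traces, both with trivial coefficients. Put
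$$\tau_\gamma(M)=2\log T_\gamma(M)+\chi_\gamma(M)\log\|\omega\|_{L^2}^2,$$
where $\omega$ is the harmonic form representing an integral generator. In the acyclic case the last term is omitted.

Let $G$ be a finite group of such symmetries with $M/G$ effective, and let $E$ be a unitary representation of $G$. Then $H^\bullet(M/G,E)=(E\otimes\mathbb C\omega)^G$. Let $|\cdot|_0$ be the metric on its determinant line for which $y\otimes\omega$ has squared length $|y|^2/|G|$. Integrals over $M/G$ are $|G|^{-1}$ times integrals over $M$, so projecting onto invariants gives
$$\log\frac{\|\cdot\|^2_{RS}}{|\cdot|_0^2}=\frac1{|G|}\sum_{\gamma\in G}\operatorname{tr}(\gamma|E)\,\tau_\gamma(M).\tag{5.1}$$

For small $\delta>0$, consider the block
$$P=\big\{(v,w)\in V^-\oplus V^+:\ \big||w|^2-|v|^2\big|\le\delta,\ \ |v||w|\le\delta\big\}.$$
Let $\partial_\pm P$ be the faces $|w|^2-|v|^2=\pm\delta$. Label $\partial_-P$ relative and all other faces absolute. The pair $(P,\partial_-P)$ is equivariantly homeomorphic to $(D(V^-),S(V^-))\times D(V^+)$, where $D$ and $S$ denote the unit disc and sphere. Also $\partial_\pm P$ is equivariantly homotopy equivalent to $S(V^\pm)$.

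For $\gamma=(\gamma_-,\gamma_+)$ write $\epsilon_\pm=\epsilon(\gamma_\pm)$, so that $\chi_\gamma(S(V^\pm))=1-\epsilon_\pm$. Define
$$c(\gamma)=\tau_\gamma(P)+\frac{\log2}2\,(2-\epsilon_--\epsilon_+).$$

**Lemma 6.** $\displaystyle\mathcal E(X)=\sum_{x\in\operatorname{Crit}f}\frac1{|G_x|}\sum_{\gamma\in G_x}\operatorname{tr}(\gamma|F_x)\,c(\gamma).$

*Proof.* By Lemma 5 it suffices to prove the corresponding formula for $W=f^{-1}[a,b]$ in two cases: $W$ has no critical point, or $[a,b]$ is the $\delta$-neighbourhood of one critical value. Each critical point $x$ in $W$ has a block $P_x/G_x\subset W$.

Let $W'$ be the closure of the complement of these blocks. The flow of $\xi$ preserves $p=|v||w|$, $v/|v|$ and $w/|w|$. It therefore identifies $W'$ with $Y'\times[a,b]$, where
$$\partial Y'=\bigsqcup_x\big(S(V_x^-)\times S(V_x^+)\big)/G_x .$$
By Lemma 5 we may choose the metrics as follows.

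- Near $p=\delta$, take $g=df^2+dp^2+g_{S(V^-)}+g_{S(V^+)}$.
- Extend $g$ over $P_x$ as an $O(V^-)\times O(V^+)$-invariant cylindrical metric, and take $h$ flat near $P_x$.
- On $W'$, take $g=df^2+g_{Y'}$ and let $h$ be pulled back from $Y'$.

The integral in $\mathcal E(W)$ now vanishes. Indeed $\theta=0$ on the blocks, and on $\Lambda W'$ the integrand is a top-degree form pulled back from $\Lambda Y'$.

Apply Proposition 4 along $\partial Y'\times[a,b]$, with the blocks on the absolute side. Both this hypersurface and $W'$ are acyclic, because $[a,b]$ has one absolute and one relative end. So no power of $2$ appears, and the isomorphism of determinant lines is restriction to the blocks. This is the isomorphism that defines the Milnor metric. By (3.1) and (5.1),
$$\log\frac{\|\cdot\|^2_{RS}}{\|\cdot\|^2_M}=-\chi(Y',\partial Y')\log2+\sum_x\frac1{|G_x|}\sum_\gamma\operatorname{tr}(\gamma|F_x)\,\tau_\gamma(P_x).$$
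Finally,
$$\chi(\partial_\pm W)=\chi(Y',\partial Y')+\sum_x\frac1{|G_x|}\sum_\gamma\operatorname{tr}(\gamma|F_x)(1-\epsilon_\pm).$$
The terms involving $Y'$ cancel in $\mathcal E(W)$. ∎

## 6. The local constant

Theorem 2 follows from Lemma 6 and the next statement.

**Proposition 7.** $c(\gamma)=\epsilon_-\big(\kappa(\gamma_+)-\kappa(\gamma_-)\big)$.

*Proof.* Apply (5.1) to all characters of $\langle\gamma\rangle$ and use Fourier inversion. Formula (3.3) and the equivariant uniqueness of collars then show that $\tau_\gamma(M)$ is independent of the invariant metric. In the same way Proposition 4 gives
$$\tau_\gamma(M)=\tau_\gamma(M_1)+\tau_\gamma(M_2)+\chi_\gamma(Y)\log2\tag{6.1}$$
for an invariant cut $M=M_1\cup_YM_2$ with $M_2$ integrally acyclic. The product formula (3.1) also holds for $\tau_\gamma$.

Let $a(\gamma)=\tau_\gamma(D(V))$, with absolute boundary. The Hodge star exchanges absolute and relative conditions, and it commutes with $\gamma$ up to the factor $\det\gamma$. The absolute and relative integral generators have reciprocal norms. Hence the disc with relative boundary has
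$$\tau_\gamma=-\epsilon(\gamma)a(\gamma),\qquad\chi_\gamma=\epsilon(\gamma).\tag{6.2}$$

**Step 1: corners.** We claim that there are universal constants $C_1,C_2$ such that
$$a(\gamma'\oplus\gamma'')=a(\gamma')+a(\gamma'')+C_1\big(1-\epsilon(\gamma')\big)\big(1-\epsilon(\gamma'')\big),\tag{6.3}$$
$$\tau_\gamma(P)=\epsilon_-\big(a(\gamma_+)-a(\gamma_-)\big)+C_2(1-\epsilon_-)(1-\epsilon_+).\tag{6.4}$$
If one of the two vector spaces is zero, both formulas follow from the definitions and (6.2). So assume that neither is zero.

For a region $\Omega\subset\mathbb R^2$ symmetric in both axes, put
$$\Omega[V',V'']=\{(v,w)\in V'\oplus V'':(|v|,|w|)\in\Omega\}.$$
The square gives $D(V')\times D(V'')$, and the disc gives $D(V'\oplus V'')$. The block $P$ comes from a curvilinear octagon, with four sides crossing the half-axes and four sides inside the open quadrants.

We also obtain such an octagon by cutting four symmetric corner triangles off the square, or four symmetric bigons off the disc, away from the axes. Any two of these octagons are related by a diffeomorphism that preserves the quadrants and commutes with the sign changes. By Whitney's theorem on even functions, this diffeomorphism and its inverse have the form
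$$(y,z)\mapsto\big(y\,q_1(y^2,z^2),\ z\,q_2(y^2,z^2)\big)$$
with $q_i$ smooth. It therefore lifts to an $O(V')\times O(V'')$-equivariant diffeomorphism.

We make this cut in three cases: the absolute disc, the absolute square, and the square with one pair of opposite sides relative. Label the new face absolute on the octagon and relative on the removed piece. The piece removed from $\Omega[V',V'']$ is $S(V')\times S(V'')\times\Omega_0$, where $\Omega_0$ is a triangle or a bigon. In each case the relative part of $\partial\Omega_0$ is a nonempty arc, so $\Omega_0$ is integrally acyclic. The cutting hypersurface is $S(V')\times S(V'')\times I$ for a labelled interval $I$.

Choose an invariant metric that is a product on the removed piece and near the cut. By (6.1) and (3.1), the value of $\tau_\gamma$ before the cut exceeds its value on the octagon by
$$\big(2\log T(\Omega_0)+\chi(I)\log2\big)\big(1-\epsilon(\gamma')\big)\big(1-\epsilon(\gamma'')\big).$$
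The first factor depends only on which of the three cases we are in. Comparing the first two cases gives (6.3). The third case, with (6.2) and the product formula, gives (6.4).

**Step 2: dimension one.** On $[0,\pi]$ with absolute ends, the 1-forms $d\cos ky$, $k\ge1$, have eigenvalues $k^2$. The reflection of the interval acts on them by $(-1)^k$, and $\|1\|^2=\pi$. Therefore
$$a(1_{\mathbb R})=\log\pi+\frac d{ds}\Big|_{0}\sum_{k\ge1}k^{-2s}=-\log2,$$
$$a(-1_{\mathbb R})=\log\pi+\frac d{ds}\Big|_{0}\sum_{k\ge1}(-1)^kk^{-2s}=\log2.$$

**Step 3: dimension two.** Let $\gamma$ be the rotation through $2\pi\alpha$, with $0\le\alpha<1$ and $\alpha\ne\frac12$. The mirrored disc is the quotient of $S^2$ by a reflection, so by (3.3) we may use the round hemisphere, of area $2\pi$.

Let $\zeta_k$ be the zeta function on $k$-forms with $\gamma$ inserted. Since $\zeta_1=\zeta_0+\zeta_2$, we have $2\log T_\gamma=(\zeta_0-\zeta_2)'(0)$. Functions satisfy the Neumann condition and 2-forms the Dirichlet condition. The spherical harmonic $Y_l^m$ has parity $(-1)^{l-m}$ across the equator. Hence
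$$(\zeta_0-\zeta_2)(s)=\sum_{l\ge1}b_l\,(l(l+1))^{-s},\qquad b_l=\sum_{|m|\le l}(-1)^{l-m}e^{2\pi im\alpha}=\frac{\cos((2l+1)\pi\alpha)}{\cos\pi\alpha}.$$
The $b_l$ are bounded, $b_0=1$, and $b_l+b_{l-1}=2\cos2\pi l\alpha$. Moreover
$$(l(l+1))^{-s}=\tfrac12\big(l^{-2s}+(l+1)^{-2s}\big)-\tfrac12\big(l^{-s}-(l+1)^{-s}\big)^2,$$
and the last term is $O(|s|^2l^{-2\operatorname{Re}s-2})$. After analytic continuation,
$$(\zeta_0-\zeta_2)(s)=\sum_{l\ge1}\frac{\cos2\pi l\alpha}{l^{2s}}-\frac12+O(s^2).$$

For $\alpha=0$ the derivative at $0$ is $-\log2\pi$, so $a(1_{\mathbb R^2})=0$. For $\alpha\neq0$ we use Hurwitz's formula
$$\sum_{l\ge1}\frac{\cos2\pi l\alpha}{l^{z}}=(2\pi)^{z-1}\Gamma(1-z)\sin\frac{\pi z}2\,\big(\zeta(1-z,\alpha)+\zeta(1-z,1-\alpha)\big)$$
and the expansion $\zeta(1-z,\alpha)=-1/z-\psi(\alpha)+O(z)$. They give
$$a(\gamma)=\psi(1)-\tfrac12\big(\psi(\alpha)+\psi(1-\alpha)\big)=\kappa(\gamma).$$

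**Step 4: the constants.** Taking $\gamma'=\gamma''=1_{\mathbb R}$ in (6.3) gives $C_1=\frac12\log2$. So (6.3) says that
$$a(\gamma)+\tfrac12\big(1-\epsilon(\gamma)\big)\log2$$
is additive under direct sums. By Steps 2 and 3, and since $\psi(1)-\psi(\frac12)=2\log2$, it equals $\kappa(\gamma)$ on $\pm1_{\mathbb R}$ and on the plane rotations above. It therefore equals $\kappa(\gamma)$ for all $\gamma$ of finite order. Substituting in (6.4) gives
$$c(\gamma)=\epsilon_-\big(\kappa(\gamma_+)-\kappa(\gamma_-)\big)+C_3(1-\epsilon_-)(1-\epsilon_+),\qquad C_3=C_2+\tfrac12\log2 .$$

To find $C_3$, apply Lemma 6 to the flat torus $\mathbb R^2/\mathbb Z^2$, with trivial $F$ and $f=\cos2\pi y+\cos2\pi z$. Here $T=1$, and the integral basis $1,dy,dz,dy\wedge dz$ is orthonormal. Since $f$ is perfect over $\mathbb Z$, the corresponding element of $\lambda$ also has Milnor norm one. So $\mathcal E(X)=0$. The two extrema contribute $0$, and each of the two saddles contributes $4C_3$. Hence $C_3=0$.

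This proves Proposition 7 and Theorem 2. ∎

## 7. Proof of Corollary 3, and examples

**Existence of stable Morse functions.** For finite group actions this is proved by Bao and Lawson [BL], and the argument is local. At a critical point $x$ that is not stable, let $z$ be the component of $v\in V_x^-$ orthogonal to the $G_x$-fixed vectors. Add $2\rho|z|^2$ to $f$, where $\rho$ is an invariant bump function in the chart, equal to $1$ near $x$.

This makes $x$ stable and does not change $f$ on the $G_x$-fixed subspace. So all new critical points have smaller isotropy groups. A sufficiently small perturbation to a Morse function preserves these properties. Descending induction on the largest isotropy order of a non-stable critical point finishes the construction.

**Proof of (a).** For stable $f$ we have $\kappa(\gamma_-)=0$ and $\kappa(\gamma_+)=\kappa(\gamma|T_xX)$. The function $\mu=\kappa(\gamma|TX)\operatorname{tr}(\gamma|F)$ is locally constant on $\Lambda X$. Stokes' theorem for $\mu\,(\nabla f)^*\Psi$ gives the Poincaré–Hopf identity
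$$\int_{\Lambda X}\mu\,e=\sum_x\frac1{|G_x|}\sum_{\gamma\in G_x}\epsilon(\gamma_-)\,\mu(x,\gamma).$$
The formula now follows from Theorem 2. If $X$ is odd-dimensional and locally orientable, every $\tilde U^\gamma$ is odd-dimensional, so $e=0$. ∎

**Proof of (b).** The hypotheses imply $\theta=0$ on $\Lambda X$. The Reidemeister metric of a compact polyhedral pair with unimodular coefficients is independent of the triangulation [Cha] and multiplicative for triples [Mi]. Take a stable $f$, and triangulate $X$ compatibly with the pieces in the proof of Lemma 6. This is possible because compact stratified sets can be triangulated [Go].

Each $Y'\times[a,b]$ collapses onto $Y'\times\{a\}\cup\partial Y'\times[a,b]$, so it contributes nothing. Each pair $(P_x,\partial_-P_x)/G_x$ is homeomorphic to the product of $(D^k,S^{k-1})$ with the cone $D(V_x^+)/G_x$, where $k=\operatorname{ind}x$. It contributes as a single $k$-cell. So $\|\cdot\|_R$ is the Milnor metric without the weights $|G_x|^{-1}$:
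$$\log\frac{\|\cdot\|_M^2}{\|\cdot\|_R^2}=-\operatorname{rk}F\sum_x(-1)^{\operatorname{ind}x}\log|G_x|.$$

For each $m$, compute the compactly supported Euler characteristic of the set of points with isotropy of order $m$. The given triangulation yields $\sum_{|G_\sigma|=m}(-1)^{\dim\sigma}$. On the other hand, each $W\setminus\partial_-W$ is the disjoint union of the open descending discs and of products with a half-open interval, along which the isotropy is constant. These products contribute zero, so we also get $\sum_{|G_x|=m}(-1)^{\operatorname{ind}x}$. Together with (a), this proves (b). ∎

**Example 1: a check on orbifolds with no manifold cover.** Let $X$ be the 2-sphere with two cone points of orders $p\ne q$, and let $F$ be trivial. Let the only critical points of $f$ be a minimum at the first cone point and a maximum at the second.

Consider $1\otimes\omega\in\lambda(X)$ with $\int_X\omega=1$. By Hodge duality its Ray–Singer norm is $1$. Its squared Milnor norm is $p^{-1}\cdot q^2/q=q/p$. So the left side of Theorem 2 is $\log p-\log q$. The right side has the same value, because Gauss's multiplication formula gives $\frac1p\sum_{j=1}^p(\psi(1)-\psi(j/p))=\log p$.

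**Example 2: dimension three.** Let $X$ be an orientable 3-orbifold and let $F$ be as in (b). The singular set consists of circles and a trivalent graph. Let the edges at a vertex $v$ have orders $p_v,q_v,r_v$. Then (b) gives
$$\frac{\|\cdot\|^2_{RS}}{\|\cdot\|_R^2}=\prod_v\left(\frac{\sqrt{p_vq_vr_v}}{|G_v|}\right)^{\operatorname{rk}F}.$$
The possible triples are $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$, with $|G_v|=2n,12,24,60$. Each ratio is less than one. So for $F\neq0$, the conical Ray–Singer metric equals the classical Reidemeister metric of the underlying space exactly when the singular set has no vertices.
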